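\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[top=25mm, bottom=20mm, left=35mm, right=35mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb N}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On a conjecture of Furstenberg}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Furstenberg's conjecture on measures invariant under two multiplicatively independent integers is known in positive dimension, by work of Rudolph and Johnson. We prove it under a size condition that allows dimension zero. It suffices that $\nu(B(x,r)) \le r^{1/\log^*(1/r)}$ for almost every $x$ and all small $r$, where $\log^*$ is the iterated logarithm. We make no ergodicity, mixing or spectral assumption. The full conjecture remains open.
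\end{abstract}

\maketitle

\section{Introduction}

\subsection{Velani, Furstenberg, and Rudolph}

Let $p,q \ge 2$ be multiplicatively independent integers, fixed for the whole paper. We call a Borel probability measure on $\bT = \bR/\bZ$ \emph{invariant} if it is preserved by both $x \mapsto px$ and $x \mapsto qx$. We write $\lambda$ for Lebesgue measure.

Structure in base $q$ is expected to force randomness in base $p$. Cassels \cite{Cas} showed that almost every point of the middle-third Cantor set is normal in base two. Host \cite{Hos} and Hochman--Shmerkin \cite{HS} extended this to all ergodic $\times q$-invariant measures of positive entropy. Recently, Chow and Yu \cite{CY} proved Velani's conjecture that the Cantor measure obeys the same law of dyadic approximation as $\lambda$. Behind all of these results lies a problem that grew out of \cite{Fur}.

\begin{conj}[Furstenberg]
\label{FurConj}
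The only invariant measure without atoms is $\lambda$.
\end{conj}

Following work of Lyons \cite{Lyo}, the case of positive entropy was settled by Rudolph \cite{Rud} for coprime $p,q$, and by Johnson \cite{Joh} in general. In terms of dimension, their result reads as follows.

\begin{thm}[Rudolph--Johnson]
\label{RJ}
Let $\nu$ be invariant. Suppose that for $\nu$-a.e.\ $x$ there exists $c(x) > 0$ such that $\nu(B(x,r)) \le r^{c(x)}$ for all small $r$. Then $\nu = \lambda$.
\end{thm}

Bourgain--Lindenstrauss--Michel--Venkatesh \cite{BLMV} gave an effective version: normalised entropy $\rho$ at a small scale forces $\nu$ to dominate approximately $\rho\lambda$, in a weak sense. If $\rho$ tends to zero with the scale, then this conclusion disappears in the limit.

There are several results in dimension zero. Einsiedler and Fish \cite{EF} proved the analogue of Conjecture \ref{FurConj} for semigroups of polynomial growth. Hochman \cite{Hoc2} showed that typical points of a non-atomic ergodic $\times q$-invariant measure have dense $\times p$-orbits. Kadyrov \cite{Kad} obtained uniform non-concentration for five or more independent multipliers. Closest to our subject, Burton and Juschenko \cite{BJ1, BJ2} proved a form of Theorem \ref{RJ} at finite resolution, and deduced rates of decay for the normalised entropy under quantitative assumptions on the Kronecker factor.

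Our aim is to weaken the hypothesis of Theorem \ref{RJ} without assuming anything in return. Put $E_0 = 1$ and $E_{i+1} = \exp(E_i)$. For $y > 1$, the iterated logarithm $\log^* y$ is the integer $i \ge 1$ for which $E_{i-1} < y \le E_i$.

\begin{thm}
\label{MainThm}
Let $\nu$ be invariant. Suppose that for $\nu$-a.e.\ $x$ there exists $c(x) > 0$ such that
\[
\nu(B(x,r)) \le r^{c(x)/\log^*(1/r)}
\]
for all small $r$. Then $\nu = \lambda$.
\end{thm}

This is one case of a criterion governed by the divergence of a series. Moreover, the hypothesis is needed at only one radius for each value of $\log^*(1/r)$, and that radius may depend on $x$. To state the general result, put
\[
D_i(x) = \sup \left\{ \frac{\log \nu(B(x,r))}{\log r} : \log^*(1/r) = i \right\}.
\]

\begin{thm}
\label{Series}
Let $\nu$ be invariant and singular with respect to $\lambda$, and let $\psi : \bN \to [0,1]$ be any function. Then, for $\nu$-a.e.\ $x$,
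\[
\sum_{i : \, D_i(x) \ge \psi(i)} \psi(i) < \infty.
\]
\end{thm}

Constant functions $\psi$ recover Theorem \ref{RJ}, and the functions $\psi(i) = c/i$ give Theorem \ref{MainThm}. The proof also places all singular invariant measures on a single thin set.

\begin{thm}
\label{Null}
There is a Borel set $\cZ \subset \bT$, depending only on $p$ and $q$, with the following two properties.
\begin{enumerate}
\item Every singular invariant measure gives $\cZ$ full mass.
\item If $c > 0$ and $h$ is a gauge function with $h(r) \le r^{c/\log^*(1/r)}$ for all small $r$, then the Hausdorff measure $\cH^h(\cZ)$ is zero.
\end{enumerate}
\end{thm}

\begin{rem}
These results fall well short of Conjecture \ref{FurConj}. The exponent $1/\log^*(1/r)$ tends to zero extremely slowly, and we say nothing about thinner measures, such as those with $\nu(B(x,r))$ of size $\exp(-\sqrt{\log(1/r)})$.
\end{rem}

\subsection{Existing and new methods}

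Fix an integer $t \ne 0$. Let $S_j(x)$ be the average of $e(tp^aq^bx)$ over a suitable set of multipliers $p^aq^b$ in $[q^j, q^{j+1})$. Suppose we know the first $j - T$ digits of $x$ in base $q$. If there are enough multipliers, then a mean value estimate shows that $|S_j(x)|$ can be large for only boundedly many choices of the next $T$ digits. This use of orthogonality goes back to Host \cite{Hos} and was made effective in \cite{BLMV}. Our version averages over real scalings, as in Hochman's proof of Host's theorem \cite{Hoc1}, and so does not need $p$ and $q$ to be coprime.

Divide the digit positions into blocks of length $T$. Call a block \emph{heavy} if the average of $S_j(x)$ over it is large, and \emph{light} otherwise. Heavy blocks carry a bounded amount of information, so the local dimension is essentially at most the proportion of light blocks. The count is of the Erd\H{o}s--Kahane type, which is also used in \cite{CY}. If $\nu$ is singular, then the ergodic theorem makes the proportion of light blocks tend to zero, for a suitable $t$ depending on $x$. This proves Theorem \ref{RJ}. It gives no rate, because the ergodic theorem has none.

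The new step is to compare each block with its surroundings. At a typical point, the average of $S_j(x)$ over a much longer range of $T'$ positions is large. A light block is therefore a place where the averages of lengths $T$ and $T'$ disagree. By $\times p$-invariance, this disagreement is no larger in $L^2(\nu)$ than the one between the corresponding $\times q$-ergodic averages of the single function $e(tx)$. The latter is square-summable along any lacunary sequence of lengths, by a standard square function estimate \cite{JOR}. Thus the proportions of light blocks are summable over well-separated scales, even though we cannot bound any one of them.

The iterated logarithm arises because the sums $S_j$ with $j \le n$ can only resolve blocks of length $O(\log n)$, whereas $T'$ must exceed $n$.

\subsection{Entropy and the rate in the ergodic theorem}

If a rate is available in the mean ergodic theorem, then the same count gives a better bound. Let $H_n(\nu)$ be the Shannon entropy of the first $n$ digits in base $q$, and put
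\[
V_t(T) = \int_\bT \Bigl| \frac1T \sum_{j=0}^{T-1} e(tq^jx) - \hat\nu(t) \Bigr|^2 \dd\nu(x).
\]

\begin{thm}
\label{Entropy}
There exists $c = c(p,q) > 0$ such that if $\nu$ is invariant, $t \ne 0$ and $\hat\nu(t) \ne 0$, then
\[
\frac{H_n(\nu)}{n} \ll \frac{V_t(\lfloor c \log n \rfloor)}{|\hat\nu(t)|^2} + \frac{\log(2|t|/|\hat\nu(t)|)}{\log n}
\qquad (n \ge e^{1/c}).
\]
\end{thm}

This is the only one of our results that uses linear forms in logarithms.

\subsection{Open problems}

\subsubsection{Thinner measures}

Does Theorem \ref{MainThm} hold with $\log\log(1/r)$, or a small power of $\log(1/r)$, in place of $\log^*(1/r)$? Our argument cannot prevent the same short light stretches from supplying the entropy over an exponentially long range of scales.

\subsubsection{Shannon entropy}

Theorem \ref{Series} concerns typical points. It gives no rate for $H_n(\nu)/n$, which might be dominated by rare events. Is there a rate valid for all singular invariant measures? For infinite convolutions of measures close to the point mass at zero, this question leads to the non-concentration problem of \cite{Kad} with two multipliers.

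\subsubsection{A single multiplier}

Is almost every point normal in base $p$ for an ergodic $\times q$-invariant measure satisfying the size condition of Theorem \ref{MainThm}? Our comparison of averages needs invariance under both maps.

\subsection*{Notation}

We identify $\bT$ with $[0,1)$, and write $\|\cdot\|$ for the distance to $\bZ$. Balls are closed. We put $e(x) = e^{2\pi i x}$ and $\hat\nu(t) = \int e(tx) \dd\nu(x)$, and $\|\cdot\|_2$ is the norm of $L^2(\nu)$. An \emph{$n$-cell} is an interval $[hq^{-n}, (h+1)q^{-n}) \subseteq [0,1)$ with $h \in \bZ$, and $I_n(x)$ is the $n$-cell containing $x$. Implied constants may depend on $p$ and $q$, and any other dependence is shown by a subscript.

\section{Preparation}

\subsection{Multipliers of comparable size}

Let $\alpha = \log p/\log q$, which is irrational. For integers $a \ge 0$, put
\[
\theta_a = p^a q^{-\lfloor a\alpha \rfloor} = q^{\{a\alpha\}} \in [1,q).
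\]
For $T \in \bN$, let $M = M(T)$ be the least denominator of a continued fraction convergent to $\alpha$ such that $M \ge q^{2T}$.

\begin{lem}[Spacing]
\label{Spacing}
We have
\[
|\theta_a - \theta_{a'}| \ge \frac1{3M} \qquad (0 \le a < a' < M)
\]
and
\begin{equation}
\label{Liouville}
\log M \ll q^{2T}.
\end{equation}
Moreover, there exists $C_0 = C_0(p,q)$ such that
\begin{equation}
\label{Baker}
M \le q^{C_0 T}.
\end{equation}
\end{lem}

\begin{proof}
Let $b < q^{2T}$ be the denominator preceding $M$. By the theory of continued fractions,
\[
\frac1{2M} < \|b\alpha\| < \frac1M,
\qquad
\|h\alpha\| \ge \|b\alpha\| \quad (1 \le h < M).
\]
The numbers $\{a\alpha\}$ with $0 \le a < M$ are therefore $1/(2M)$-separated. The derivative of $u \mapsto q^u$ on $[0,1]$ is at least $\log 2 > 2/3$, which gives the first claim.

Let $b'$ be the integer nearest to $b\alpha$. The integers $p^b$ and $q^{b'}$ are distinct and at most $qp^b$, so
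\[
\|b\alpha\| \log q = |\log p^b - \log q^{b'}| \ge \frac1{qp^b}.
\]
As $M < 1/\|b\alpha\|$, this proves \eqref{Liouville}. The theory of linear forms in logarithms \cite{BW} gives $\|b\alpha\| \ge (2b)^{-C}$ for some $C = C(p,q)$, and \eqref{Baker} follows.
\end{proof}

\subsection{Large values of exponential sums}

The bound in the next lemma does not depend on the length $L$ of the range.

\begin{lem}[Few large values]
\label{Large}
Let $T \in \bN$ and $M = M(T)$. Let $L \le M$ be a positive integer, let $t \ne 0$ be an integer, and let $0 < \beta \le 1$. Put
\[
P(y) = \frac1M \sum_{a=0}^{M-1} c_a e(t\theta_a y),
\]
where $|c_a| \le 1$ for all $a$. Then at most $1300 q|t|\beta^{-3}$ of the intervals $[h,h+1)$, for $h = 0, 1, \ldots, L-1$, contain a point at which $|P| \ge \beta$.
\end{lem}

\begin{proof}
The Fej\'er kernel
\[
w(y) = \left( \frac{\sin(\pi y/(4L))}{\pi y/(4L)} \right)^2
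\]
is at least $4/\pi^2$ on $[-2L,2L]$, and its Fourier transform is $4L\max\{0, 1 - 4L|\xi|\}$. By Lemma \ref{Spacing}, for each $a$ there are at most $1 + 3M/(2L)$ values of $a'$ with $|t\theta_a - t\theta_{a'}| < 1/(4L)$. Expanding the square in $\int |P|^2 w$, we obtain
\begin{equation}
\label{MeanValue}
\int_{-2L}^{2L} |P(y)|^2 \dd y \le \frac{\pi^2}4 \cdot \frac{4L}{M^2} \cdot M \left( 1 + \frac{3M}{2L} \right) < 25.
\end{equation}

In each interval being counted, choose a point at which $|P| \ge \beta$. Since $|P'| \le 2\pi q|t|$, we have $|P| \ge \beta/2$ within distance $\beta/(4\pi q|t|) < 1/2$ of that point. The integral of $|P|^2$ over this neighbourhood is at least $\beta^3/(8\pi q|t|)$. The neighbourhoods lie in $[-2L,2L]$, and no real number belongs to more than two of them. By \eqref{MeanValue}, there are at most $400\pi q|t|\beta^{-3}$ of them.
\end{proof}

\subsection{Inputs from ergodic theory}

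In this subsection, $\nu$ is an invariant measure. We use two classical theorems, for which see \cite[Chapters 1 and 6]{Kre}.

\begin{lem}[Maximal inequality]
\label{Maximal}
Let $g \in \bN$ be such that $x \mapsto gx$ preserves $\nu$. If $\cB \subseteq \bT$ is Borel and $\delta > 0$, then
\[
\nu \Bigl\{ x : \sup_{N \ge 1} \frac1N \sum_{k=0}^{N-1} \one_\cB(g^kx) \ge \delta \Bigr\} \le \frac{\nu(\cB)}{\delta}.
\]
\end{lem}

\begin{lem}[Dunford--Zygmund]
\label{Pointwise}
For each $t \in \bZ$, the averages
\[
R^t_{A,B}(x) = \frac1{AB} \sum_{a=0}^{A-1} \sum_{b=0}^{B-1} e(tp^aq^bx)
\]
converge for $\nu$-a.e.\ $x$, as $\min\{A,B\} \to \infty$.
\end{lem}

Write $\phi_t(x)$ for this limit when it exists. Let $\cE$ be the set of $x$ such that $\phi_t(x)$ exists and vanishes for every $t \ne 0$.

\begin{lem}
\label{Split}
We have $\lambda(\cE) = 1$, and the restriction of $\nu$ to $\cE$ is $\nu(\cE)\lambda$. In particular, if $\nu$ is singular then $\nu(\cE) = 0$.
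\end{lem}

\begin{proof}
The integers $p^aq^b$ are distinct, so $\int |R^t_{A,B}|^2 \dd\lambda = 1/(AB)$ for $t \ne 0$. Lemma \ref{Pointwise}, applied to $\lambda$, now gives $\lambda(\cE) = 1$.

Replacing $x$ by $px$ or $qx$ changes $R^t_{A,B}(x)$ by at most $2/\min\{A,B\}$. Hence $\cE$ equals its preimage under each map, and both maps preserve the restriction of $\nu$ to $\cE$. For $t \ne 0$, dominated convergence yields
\[
\int_\cE e(tx) \dd\nu(x) = \int_\cE R^t_{A,B} \dd\nu \longrightarrow 0,
\]
so the restriction is a multiple of $\lambda$.
\end{proof}

For $T \in \bN$ and $f : \bT \to \mathbb C$, put
\[
A_Tf(x) = \frac1T \sum_{j=0}^{T-1} f(q^jx).
\]
The following is a simple case of the estimates in \cite{JOR}. We include the proof.

\begin{lem}[Square function]
\label{Square}
Let $(T_i)$ be a sequence of positive integers with $T_{i+1} \ge 2T_i$ for all $i$. Then, for $f \in L^2(\nu)$,
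\[
\sum_i \|A_{T_i}f - A_{T_{i+1}}f\|_2^2 \ll \|f\|_2^2.
\]
\end{lem}

\begin{proof}
Composition with $x \mapsto qx$ is an isometry of $L^2(\nu)$. Herglotz's theorem therefore provides a measure $\sigma$ on $[-1/2,1/2)$, of mass $\|f\|_2^2$, such that
\[
\|A_Tf - A_{T'}f\|_2^2 = \int |m_T - m_{T'}|^2 \dd\sigma,
\qquad
m_T(\xi) = \frac1T \sum_{j=0}^{T-1} e(j\xi).
\]
For $0 < |\xi| \le 1/2$, we have $|1 - m_T(\xi)| \le \pi T|\xi|$ and $|m_T(\xi)| \le 1/(2T|\xi|)$. Thus
\[
|m_{T_i}(\xi) - m_{T_{i+1}}(\xi)| \le \min \left\{ 2\pi T_{i+1}|\xi|, \ \frac1{T_i|\xi|}, \ 2 \right\}.
\]
Use the first bound when $T_{i+1}|\xi| \le 1$, and the second when $T_i|\xi| \ge 1$. Both give geometric series, and at most one index remains. The sum of the squares is therefore $O(1)$, uniformly in $\xi$, and it vanishes at $\xi = 0$. Integrating against $\sigma$ completes the proof.
\end{proof}

\section{Main technical estimate}
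\label{Tech}

No measure appears in this section. Fix an integer $t \ne 0$, a real number $\beta \in (0,1]$, and $T \in \bN$. Let $M = M(T)$, and let $J$ be the least multiple of $T$ exceeding $\alpha M$. For $0 \le a < M$ and $j \ge J$, the number
\[
\theta_aq^j = p^aq^{j - \lfloor a\alpha \rfloor}
\]
is a product of non-negative powers of $p$ and $q$. We may therefore define functions on $\bT$ by
\[
S_j(x) = \frac1M \sum_{a=0}^{M-1} e(t\theta_aq^jx) \quad (j \ge J),
\qquad
F(x) = \frac1T \sum_{j=J}^{J+T-1} S_j(x).
\]
An integer $k \ge 0$ is \emph{heavy} for $x$ if $|F(q^{kT}x)| \ge \beta$, and \emph{light} for $x$ otherwise. Let $u_N(x)$ count the integers $k \in [0,N)$ that are light for $x$, and put
\[
K = 20800 q|t|\beta^{-4}.
\]

\begin{thm}
\label{Count}
Let $n \in \bN$, let $N = \lceil n/T \rceil$, and let $u \ge 0$. Then the set $\{x : u_N(x) \le u\}$ meets at most
\[
q^{J + Tu}(2K)^N
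\]
of the $n$-cells.
\end{thm}

\subsection{One block}

\begin{lem}
\label{Block}
Let $k \ge 0$ and $m = J + kT$, and let $I$ be an $(m-T)$-cell. Then at most $K$ of the $m$-cells in $I$ contain a point for which $k$ is heavy.
\end{lem}

\begin{proof}
Let $x_0$ be the left endpoint of $I$. Fix $j \in [m, m+T)$, and write the points of $I$ as
\[
x = x_0 + q^{-j}y, \qquad 0 \le y < L := q^{j-m+T}.
\]
Then $L \le q^{2T} \le M$, and $S_j(x)$ is the sum $P(y)$ of Lemma \ref{Large} with $c_a = e(t\theta_aq^jx_0)$. The $j$-cells in $I$ correspond to the intervals $[h,h+1)$. Hence the set
\[
X_j = \{x \in I : |S_j(x)| \ge \beta/2\}
\]
meets at most $10400q|t|\beta^{-3}$ of the $j$-cells. As $j \ge m$, it meets at most that many $m$-cells.

Now suppose that $k$ is heavy for $x \in I$. Since
\[
F(q^{kT}x) = \frac1T \sum_{j=m}^{m+T-1} S_j(x)
\]
and $|S_j| \le 1$, the point $x$ lies in $X_j$ for at least $\beta T/2$ values of $j$. Counting the pairs consisting of an index $j$ and an $m$-cell meeting $X_j$, we find that the number of $m$-cells containing such a point is at most
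\[
\frac{T \cdot 10400q|t|\beta^{-3}}{\beta T/2} = K. \qedhere
\]
\end{proof}

\subsection{Many blocks}

We now prove Theorem \ref{Count}. Fix $U \subseteq \{0,1,\ldots,N-1\}$ with $\#U \le u$, and let $X_U$ be the set of points whose light indices in $[0,N)$ are exactly the elements of $U$.

There are $q^{J-T}$ cells of generation $J - T$. For $k = 0, 1, \ldots, N-1$ in turn, pass from generation $J + (k-1)T$ to generation $J + kT$. If $k \in U$, then the number of cells meeting $X_U$ is multiplied by at most $q^T$. If $k \notin U$, then it is multiplied by at most $K$, by Lemma \ref{Block}. Thus $X_U$ meets at most $q^{J+Tu}K^N$ cells of generation $J + (N-1)T$.

Since $J + (N-1)T \ge NT \ge n$, the same bound holds for $n$-cells. There are at most $2^N$ choices of $U$, and the theorem follows.

\section{Local dimension}

We apply \S\ref{Tech} with
\[
T = T_i := \lceil E_{i-5} \rceil \qquad (i \ge 5),
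\]
and denote the resulting objects by $M_i$, $J_i$, $F_i$ and $u_{i,N}$. Note that $T_{i+1} \ge 2T_i$. By \eqref{Liouville},
\[
\log J_i \ll q^{2T_i} \ll E_{i-4}^{2\log q} = o(E_{i-3}),
\]
and so
\begin{equation}
\label{Sizes}
T_i \le J_i = E_{i-2}^{o(1)} \qquad (i \to \infty).
\end{equation}

\subsection{Light blocks are rare}

Put
\[
L_i(x) = \max_{1 \le N \le 3E_{i-1}} \frac{u_{i,N}(x)}N.
\]
This depends on $t$ and $\beta$, but not on any measure.

\begin{lem}
\label{Rare}
Let $\nu$ be invariant, let $t \ne 0$, let $0 < \beta \le 1$, and let $\psi : \bN \to [0,1]$. Then, for $\nu$-a.e.\ $x$ with $|\phi_t(x)| > 2\beta$,
\[
\sum_{i : \, L_i(x) \ge \psi(i)} \psi(i) < \infty.
\]
\end{lem}

\begin{proof}
Let $f(x) = e(tx)$. By definition,
\begin{equation}
\label{Fformula}
F_i(x) = \frac1{M_i} \sum_{a=0}^{M_i-1} (A_{T_i}f)(\theta_aq^{J_i}x).
\end{equation}
We compare this with the longer average
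\[
G_i(x) = \frac1{M_i} \sum_{a=0}^{M_i-1} (A_{T_{i+5}}f)(\theta_aq^{J_i}x),
\]
and put
\[
\cB_i = \{x : |F_i(x) - G_i(x)| \ge \beta\}.
\]
Multiplication by each integer $\theta_aq^{J_i}$ preserves $\nu$, so
\[
\|F_i - G_i\|_2 \le \|A_{T_i}f - A_{T_{i+5}}f\|_2 \le \sum_{l=i}^{i+4} \|A_{T_l}f - A_{T_{l+1}}f\|_2.
\]
Chebyshev's inequality and Lemma \ref{Square} now give
\begin{equation}
\label{Summable}
\sum_i \nu(\cB_i) \ll \beta^{-2}.
\end{equation}

Define
\[
L_i^*(x) = \sup_{N \ge 1} \frac1N \sum_{k=0}^{N-1} \one_{\cB_i}(q^{kT_i}x).
\]
By Lemma \ref{Maximal}, we have $\psi(i)\,\nu\{L_i^* \ge \psi(i)\} \le \nu(\cB_i)$. Summing over $i$ and using \eqref{Summable}, we see that
\[
\sum_{i : \, L_i^*(x) \ge \psi(i)} \psi(i)
\]
is $\nu$-integrable, and hence finite almost everywhere. It remains to show that if $|\phi_t(x)| > 2\beta$, then $L_i(x) \le L_i^*(x)$ for all large $i$.

Let $0 \le k < 3E_{i-1}$. The quantity $G_i(q^{kT_i}x)$ is an average of the numbers $e(tp^aq^bx)$. Here $0 \le a < M_i$ and, for each $a$, the exponent $b$ runs over $T_{i+5}$ consecutive integers starting from
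\[
J_i + kT_i - \lfloor a\alpha \rfloor \in [0, \, J_i + 3E_{i-1}T_i].
\]
Since $T_{i+5} \ge E_i$, it follows from \eqref{Sizes} that
\[
|G_i(q^{kT_i}x) - R^t_{M_i,T_{i+5}}(x)| \le \frac{2(J_i + 3E_{i-1}T_i)}{E_i} \longrightarrow 0,
\]
uniformly in $k$. Also $R^t_{M_i,T_{i+5}}(x) \to \phi_t(x)$. Therefore, once $i$ is large in terms of $x$,
\[
|G_i(q^{kT_i}x)| \ge 2\beta \qquad (0 \le k < 3E_{i-1}).
\]
If such a $k$ is light for $x$, then $|F_i(q^{kT_i}x)| < \beta$, and so $q^{kT_i}x \in \cB_i$. This proves that $L_i(x) \le L_i^*(x)$.
\end{proof}

\subsection{From light blocks to balls}

\begin{lem}
\label{Balls}
Let $\nu$ be a Borel probability measure on $\bT$, let $t \ne 0$, and let $0 < \beta \le 1$. There exists $C = C(p,q,t,\beta)$ such that, for $\nu$-a.e.\ $x$ and all large $i$,
\[
D_i(x) \le 2L_i(x) + C/T_i.
\]
\end{lem}

\begin{proof}
Let $i \ge 5$, let $n > E_{i-2}/\log q$ be an integer, and put $N = \lceil n/T_i \rceil$. For each $u \in \{0,1,\ldots,N\}$, Theorem \ref{Count} shows that the set of $x$ satisfying
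\[
u_{i,N}(x) = u, \qquad \nu(I_n(x)) < n^{-4}q^{-J_i - T_iu}(2K)^{-N}
\]
has measure at most $n^{-4}$. As $N \le n$, the sum of these measures over $u$, $n$ and $i$ is finite. By the first Borel--Cantelli lemma, for $\nu$-a.e.\ $x$, all large $i$, and all $n > E_{i-2}/\log q$, we have
\begin{equation}
\label{Info}
-\log\nu(I_n(x)) \le 4\log n + (J_i + T_iu_{i,N}(x))\log q + N\log(2K).
\end{equation}

Now suppose $\log^*(1/r) = i$, so that $E_{i-2} < \log(1/r) \le E_{i-1}$. Put $n = \lceil \log(1/r)/\log q \rceil$. Then
\[
I_n(x) \subseteq B(x,r), \qquad \log(1/r) > (n-1)\log q, \qquad \frac{E_{i-2}}{\log q} < n \le 3E_{i-1}.
\]
In particular, $u_{i,N}(x) \le NL_i(x)$. For large $i$, it follows from \eqref{Sizes} that
\[
\frac{T_iN}{n-1} \le 2, \qquad \frac{J_i + \log n}{n-1} \le \frac1{T_i}.
\]
Dividing \eqref{Info} by $(n-1)\log q$, we conclude that
\[
\frac{\log\nu(B(x,r))}{\log r} \le 2L_i(x) + O_{t,\beta}(1/T_i). \qedhere
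\]
\end{proof}

\subsection{Proof of Theorem \ref{Series}}

By Lemmas \ref{Pointwise} and \ref{Split}, for $\nu$-a.e.\ $x$ there exist $t \ne 0$ and $\beta$ with $1/\beta \in \bN$ such that $|\phi_t(x)| > 2\beta$. There are countably many pairs $(t,\beta)$, so we may fix one and consider only the corresponding points $x$.

By Lemma \ref{Balls}, for almost every such $x$ and all large $i$, the inequality $D_i(x) \ge \psi(i)$ implies that
\[
L_i(x) \ge \psi(i)/4 \qquad \text{or} \qquad \psi(i) \le 2C/T_i.
\]
The sum of $\psi(i)$ over indices of the first kind is finite almost everywhere, by Lemma \ref{Rare} applied to $\psi/4$. The sum over indices of the second kind is finite because $\sum_i 1/T_i < \infty$. This proves the theorem.

\subsection{Proof of Theorem \ref{MainThm}}

Suppose that $\nu \ne \lambda$. Then $\nu(\cE) < 1$, by Lemma \ref{Split}. By the same lemma, the normalised restriction of $\nu$ to $\bT \setminus \cE$ is
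\[
\nu' = \frac{\nu - \nu(\cE)\lambda}{1 - \nu(\cE)},
\]
and it is invariant and singular. As $\nu'$ is bounded by a constant multiple of $\nu$, it satisfies the hypothesis of the theorem with $c(x)/2$ in place of $c(x)$.

Form $D_i$ using $\nu'$. There exist $m \in \bN$ and a set of positive $\nu'$-measure on which $D_i(x) \ge 1/(mi)$ for all large $i$. Since the harmonic series diverges, this contradicts Theorem \ref{Series} with $\psi(i) = 1/(mi)$.

\subsection{Proof of Theorem \ref{Null}}

For large $i$, put
\[
n_i = \lfloor E_{i-1}/\log q \rfloor, \qquad N_i = \lceil n_i/T_i \rceil,
\]
so that $\log^*(q^{n_i}) = i$ and $N_i \le 3E_{i-1}$. For $t \ne 0$, for $\beta$ with $1/\beta \in \bN$, and for $m \in \bN$, define
\[
\cZ_i(t,\beta,m) = \left\{ x : u_{i,N_i}(x) \le \frac{N_i}{mi} \right\},
\qquad
\cZ = \bigcup_{t,\beta} \, \bigcap_{m \in \bN} \, \limsup_{i \to \infty} \cZ_i(t,\beta,m).
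\]

Let $\nu$ be singular and invariant. If $x \notin \cZ_i(t,\beta,m)$, then $L_i(x) \ge 1/(mi)$. By Lemma \ref{Rare}, almost every $x$ with $|\phi_t(x)| > 2\beta$ must therefore lie in $\cZ_i(t,\beta,m)$ for infinitely many $i$, for each $m$. Lemmas \ref{Pointwise} and \ref{Split} now give $\nu(\cZ) = 1$.

For the second assertion, fix $t$ and $\beta$, and take $m \ge 6/c$. By Theorem \ref{Count} and \eqref{Sizes}, if $i$ is large then $\cZ_i(t,\beta,m)$ is covered by at most
\[
q^{J_i + T_iN_i/(mi)}(2K)^{N_i} \le q^{3n_i/(mi)} \le q^{cn_i/(2i)}
\]
intervals of length $q^{-n_i}$. Since $h(q^{-n_i}) \le q^{-cn_i/i}$ and $\sum_i q^{-cn_i/(2i)} < \infty$, the set $\limsup_i \cZ_i(t,\beta,m)$ is $\cH^h$-null. Taking the union over $t$ and $\beta$ gives $\cH^h(\cZ) = 0$.

\section{Entropy}

In this final section, we prove Theorem \ref{Entropy}. Let $c = 1/(2C_0\log q)$, with $C_0$ as in Lemma \ref{Spacing}. We apply \S\ref{Tech} with
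\[
T = \lfloor c\log n \rfloor, \qquad \beta = |\hat\nu(t)|/2, \qquad N = \lceil n/T \rceil.
\]
By \eqref{Baker}, we have $M \le \sqrt n$, and so $J \ll \sqrt n$.

Let $f(x) = e(tx)$. As in \eqref{Fformula}, the function $F$ is an average of compositions of $A_Tf$ with maps that preserve $\nu$. Hence $\|F - \hat\nu(t)\|_2^2 \le V_t(T)$. If $|F(x)| < \beta$, then $|F(x) - \hat\nu(t)| > \beta$. By invariance and Chebyshev's inequality,
\[
\int_\bT u_N \dd\nu = N\,\nu\{x : |F(x)| < \beta\} \le N\beta^{-2}V_t(T).
\]

The function $u_N$ takes at most $N + 1$ values. Given its value, Theorem \ref{Count} bounds the number of possibilities for the first $n$ digits. Therefore
\begin{align*}
H_n(\nu) &\le \log(N+1) + \Bigl( J + T\int_\bT u_N \dd\nu \Bigr)\log q + N\log(2K) \\
&\ll \sqrt n + n\beta^{-2}V_t(T) + \frac{n}{\log n}\log(|t|/\beta).
\end{align*}
Dividing by $n$ completes the proof.

\end{document}
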